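# The Morava K-theory of QX and of iterated loop spaces of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** At odd primes and all heights we determine the Morava K-theory of the free $E_\infty$-algebra on an arbitrary spectrum, and hence of $QY$ for every connected space $Y$. We then compute $K(n)_*\Omega^mS^d$ algebraically, for all $m<d$ and in all Snaith weights, when $n\le 2p-2$. With no restriction on $n$, we show that its Poincaré series is rational and count its polynomial generators.

## 1. Introduction

Kuhn [K1] starts from the problem of determining the generalized homology of a mapping space from homological information about the target. He proves an injectivity theorem for spaces such as $\Omega^m\Sigma^mY$. For Morava K-theory the groups themselves have remained unknown, both for $m=\infty$ and for $Y$ a sphere. This paper addresses these two cases.

### Previous results

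- **The case $m=\infty$.** McClure [Mc] computed $K(1)_*QY$ for all $Y$. At higher heights the results of Kashiwabara [Ka], Strickland [S1] and Rezk [R1] require an evenness or flatness hypothesis. Hunton [Hu] treated the cyclic $p$-th extended power of an arbitrary space.
- **Spheres.** The group $K(n)_*\Omega^mS^d$ was computed by Yamaguchi [Ya] for $m=2$, by Tamaki [Tam] for $m=3,4$, and by Langsetmo [La] for $n=1$. Ravenel [Ra] proposed a conjectural program for the general case. Brantner, Hahn and Knudsen [BHK] constructed a spectral sequence and computed the summand of weight $p$. The general problem is listed as open in [Kn].

### Notation

Throughout, $p$ is odd and $n\ge1$. Let $E$ be the Morava E-theory of the height $n$ Honda formal group over $\mathbb F_p$. Let $\mathcal O=\pi_0E$, with maximal ideal $\mathfrak m$, and put $K=E/\mathfrak m$. We grade K-homology by parity, so $K_*Y=K(n)_*Y/(v_n-1)$. The letter $\ell$ denotes length.

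For an $E$-module $X$, put
$$\mathbb PX=\bigoplus_{w\ge0}\mathbb P_wX,\qquad \mathbb P_wX=L_{K(n)}(X^{\otimes w})_{h\Sigma_w},\qquad H(X)=\pi_*(K\otimes_E\mathbb PX).$$
Then $H(X)$ is a bicommutative Hopf algebra, graded by the *weight* $w$. For a connected space $Y$, the stable splitting of $QY$ gives $K_*QY\cong H(E\otimes Y)$ as algebras. This is an isomorphism of Hopf algebras if $Y$ is a suspension.

Such a Hopf algebra is determined by its odd primitives $U$ and the Dieudonné module $(D,F,V)$ of its even part (§2). In our theorems both are concentrated in weights $p^i$, and we write $U_i$ and $D_i$ for these components.

Let $P_w:\mathcal O\to E^0B\Sigma_w$ be the total power operation. Put
$$J_i=\{a\in\mathcal O: P_w(a)\text{ vanishes in }K^0B\Sigma_w\text{ for }1\le w\le p^i\},\qquad A_i=\mathcal O/J_i,$$
with $J_i=\mathcal O$ for $i<0$. These ideals form the Witt filtration of [BSY, R3]; our $J_i$ is Rezk's $\mathbb I_{i+1}$. Taccani [Tac] gives a recursion for them in terms of isogenies. We have $J_0=\mathfrak m$, and $J_i=(p^{i+1})$ when $n=1$.

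### Results

**Theorem A.** *The ideal $J_i$ is generated by a regular sequence $f_1,\dots,f_n$, and $J_{i-1}/J_i$ is generated by one element $\epsilon_i$. Put $X/J_i=X\otimes E/f_1\otimes\dots\otimes E/f_n$. For every $E$-module $X$ there are natural isomorphisms*
$$D_iH(X)\cong\pi_0(X/J_i),\qquad U_iH(X)\cong\epsilon_i\,\pi_1(X/J_i).$$
*Give $E/J_i$ its homotopy commutative $E$-ring structure. Then $V$ is induced by the unique ring map $E/J_i\to E/J_{i-1}$. The map $F$ is induced by the unique $E/J_i$-linear map $E/J_{i-1}\to E/J_i$ sending $1$ to $p$. This determines the Hopf algebra $H(X)$.*

*If $X$ is perfect, put $a_i=\ell\,\pi_0(X/J_i)$ and $b_i=\ell\,\pi_1(X/J_i)$. Then*
$$\sum_w\dim H(X)_w\,z^w=\prod_{i\ge0}\frac{(1+z^{p^i})^{\,b_i-b_{i-1}}}{(1-z^{p^i})^{\,a_i-a_{i-1}}}.$$

By [K2], this also computes $K_*\Omega^\infty Z$ for every sufficiently connected spectrum $Z$ with $K(j)_*Z=0$ for $1\le j<n$.

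For spheres we need Strickland's rings $\mathcal O_j=E^0B\Sigma_{p^j}/(\text{transfers})$, which classify isogenies of degree $p^j$. We view $\mathcal O_j$ as an $\mathcal O$-bimodule. The right action is the usual one and records the source of the isogeny. The left action is through the power operation $\tau_j:\mathcal O\to\mathcal O_j$ and records the target.

Let $e\in\mathcal O_1$ be the derivative of the universal isogeny of degree $p$. Let $C^*$ be the tensor algebra on $\mathcal O_1$ modulo the image of the composition map $\mathcal O_2\to\mathcal O_1\otimes\mathcal O_1$. For $r\ge0$, right multiplication by the element $e^r\in\mathcal O_1=C^1$ gives a complex of finite groups
$$C(r,i):\qquad A_i\to C^1\otimes A_{i-1}\to\cdots\to C^n\otimes A_{i-n}.$$
Multiplication by $p$ defines $F:C(r,i-1)\to C(r,i)$. Projection defines $V$ in the other direction.

**Theorem B.** *Let $d$ be odd and $3\le m<d$. There is a spectral sequence of Dieudonné modules with $\mathcal E_2^{s,t}=0$ for $t$ even and*
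$$\mathcal E_2^{s,2r+1}=H^sC(r,i)\ \Longrightarrow\ D_iK_*\Omega^mS^d,\qquad m=2r+1-s.$$
*If $n\le2p-2$, or if $m<2p$, it collapses in total degree $m$. In that case $\lambda_i:=\ell\,D_iK_*\Omega^mS^d$ is given by*
$$\lambda_i=\sum_{2r+1-s=m}\ell\,H^sC(r,i).$$

**Theorem C.** *Let $d$ be odd and $3\le m<d$, with $n$ arbitrary.*

1. *The sequence $\lambda_i$ is nondecreasing and eventually equal to a constant $\lambda_\infty$. The Poincaré series of $K_*\Omega^mS^d$ by Snaith weight is the rational function*
$$g(z)\prod_{i\ge1}\left(\frac{1+z^{p^i}}{1-z^{p^i}}\right)^{\lambda_i-\lambda_{i-1}},$$
*where $g=1/(1-z)$ for $m$ odd and $g=1+z$ for $m$ even. The number of exterior generators is $\lambda_\infty+(-1)^m$.*
2. *Modulo nilpotents, $K_*\Omega^mS^d$ is a polynomial algebra on exactly $\binom{n+r}{n}$ generators if $m=2r+1$. It is $\mathbb F_p$ if $m$ is even.*
3. *The number $\lambda_\infty$ is at most the coefficient of $z^{m-1}$ in*
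$$\frac1{(1-z)^n(1-z^2)}.$$
*Equality holds if $n\le2p-2$ or $m<2p$.*

For example, at height 2 the Poincaré series has a pole at $z=1$ of order exactly $\lfloor(m+1)^2/4\rfloor$.

The cases $m\le 2$ are known, and even spheres reduce to odd ones by the $p$-local splitting $\Omega S^{2l}\simeq S^{2l-1}\times\Omega S^{4l-1}$. By the Thom isomorphism, the theorems also apply to unordered configuration spaces of $\mathbb R^m$.

Theorem B determines the Dieudonné module only up to extensions, and I do not exclude differentials when both $n>2p-2$ and $m\ge2p$. I make no claim about the particular formulation of Ravenel's conjecture.

The model for Theorem A is the theorem of Goerss, Lannes and Morel [GLM, Go]. It says that Brown–Gitler spectra represent the Dieudonné modules of the ordinary homology of infinite loop spaces. The use of the Koszul complex in §5 is parallel to that of Behrens and Rezk [BR].

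## 2. An exactness lemma

### Hopf algebras

Our Hopf algebras are bicommutative over $\mathbb F_p$, graded by parity and weight, and equal to $\mathbb F_p$ in weight zero. We recall some standard facts [Sc, Go, HRW].

They form an abelian category. Each splits naturally as $H^{ev}\otimes\Lambda(U)$, where $H^{ev}$ is even and $U$ is the space of odd primitives.

The Dieudonné module $DH$ of $H^{ev}$ is an exact functor of $H$, and it determines $H^{ev}$. It is graded by weight. The operator $F$ multiplies weights by $p$, the operator $V$ divides them by $p$, and $FV=VF=p$. The cokernel of $F$ and the kernel of $V$ are the indecomposables and the primitives of $H^{ev}$.

Call $H$ *typical* if $DH$ is concentrated in weights $p^i$. In that case $D_iH$ is the multiplicative group of *curves*
$$x=1+x_1+\dots+x_{p^i},\qquad x_w\text{ even of weight }w,\qquad \Delta x_w=\sum_{a+b=w}x_a\otimes x_b,$$
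with products truncated above weight $p^i$. Here $V$ is truncation, $Fx=x^p$, and the map to the indecomposables is $x\mapsto x_{p^i}$.

Suppose $H$ is typical and of finite type. Let $u_w$ be the dimension of $U$ in weight $w$. The simple even Hopf algebras are the $\mathbb F_p[x]/x^p$, so the Poincaré series of $H$ is
$$\prod_w(1+z^w)^{u_w}\prod_i(1-z^{p^i})^{-(\ell D_i-\ell D_{i-1})}.\tag{1}$$
Replacing $1+z^w$ by $1-z^w$ gives the series $\chi_H(z)$ of Euler characteristics.

### Cofibre sequences of algebras

Let $\mathcal A$ be the $\infty$-category of weight-graded $E_\infty$-algebras in $K(n)$-local $E$-modules that equal $E$ in weight zero. It is pointed, its coproduct is $\otimes$, and its suspension is $BR=E\otimes_RE$.

Write $\mathsf KR=\pi_*(K\otimes_ER)$. Say that $R$ has finite type if $\mathsf KR$ is finite-dimensional in each weight. Cofibres preserve finite type. Since $B^2R$ is an abelian cogroup, $\mathsf KB^2R$ is a Hopf algebra.

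The next proof follows the analysis of Hopf algebra spectral sequences by Moore and Smith [MS].

**Lemma 2.1.** *Let $R'\to R\to R''$ be the double suspension of a cofibre sequence of finite type objects of $\mathcal A$.*

1. *The sequence $D\mathsf KR'\to D\mathsf KR\to D\mathsf KR''$ is exact.*
2. *Let $\sigma$ be the homology suspension from the indecomposables of $\mathsf KR'$ to the primitives of $\mathsf KBR'$. It is injective on odd indecomposables, and its image contains all odd primitives.*

*Proof.* Consider the bar spectral sequence for $R''=R\otimes_{R'}E$. It is a functor of the arrow $R'\to R$, and it takes coproducts of arrows to tensor products. Our arrow is an abelian cogroup, so this is a spectral sequence of Hopf algebras. It is finite in each weight. We work with its dual $\mathcal E_r$, in which $d_r$ raises filtration by $r$ and changes total parity.

Let $N$ and $L$ be the kernel and cokernel of $\mathsf KR'\to\mathsf KR$. Change of rings gives
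$$\mathcal E_2=L^\vee\otimes\operatorname{Ext}_N(\mathbb F_p,\mathbb F_p).$$
By Borel's structure theorem for $N$, this has the form $(L^\vee)^{ev}\otimes S\otimes\Lambda(W)$. Here $W$ consists of odd primitives of filtration $0$ or $1$, and $S$ is polynomial on even classes of filtration $1$ and $2$. Since $p$ is odd, the generators of $S$ can be chosen primitive.

We prove by induction that
$$\mathcal E_r=(L^\vee)^{ev}\otimes S_r\otimes\Lambda(W_r),\tag{2}$$
where $W_r\subset W$ and $S_r$ is the quotient of $S$ by primitives whose filtrations lie between $2$ and $r$.

First, $d_r$ vanishes on $(L^\vee)^{ev}\otimes S_r$. Otherwise choose an element $x$ there of least weight with $d_rx\ne0$. Then $d_rx$ is an odd primitive of filtration at least $2$, and there are none.

Next, $d_r$ maps $W_r$ to primitives of $S_r$ of filtration $r$ or $r+1$. Choose a homogeneous basis $y_j$ of the image. The primitives of $S$ form a free module over the $p$-th power map, and the relations defining $S_r$ have filtration at most $r$. So the $p$-th power map is injective on primitives of $S_r$ of filtration at least $r$. Also $rp^a\ne(r+1)p^b$ for all $a,b$, by parity.

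Hence the $y_j$ freely generate a polynomial Hopf subalgebra. The algebra $S_r$ is free over it, so the $y_j$ form a regular sequence. This gives (2) for $r+1$, with $S_{r+1}=S_r/(y_j)$ and $W_{r+1}=\ker(d_r|W_r)$.

Thus $(L^\vee)^{ev}$ survives, so it lies in the image of $(\mathsf KR'')^\vee\to(\mathsf KR)^\vee$. This proves part 1.

For part 2, apply (2) to $R'\to E\to BR'$. The edge map in filtration $1$ is dual to $\sigma$. All even classes of filtration $1$ survive, which gives the injectivity. All odd indecomposables of $\mathcal E_\infty$ have filtration $1$, which gives the statement about the image. ∎

## 3. Proof of Theorem A

We use two known results.

**(I)** [S1, R1, R2] The functors $\mathbb P_w$ preserve finite free modules. The algebra $\pi_*\mathbb PE$ is polynomial on even generators of $p$-power weights. Its primitives in degree zero form the ring $\Gamma$ of additive operations. The algebra $\pi_*\mathbb P\Sigma^{-1}E$ is exterior on its odd primitives, and suspension identifies these with $\Gamma$.

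**(II)** Cofreeness [BSY, Theorem 3.4; R3]. The map $a\mapsto(P_w(a))_w$ is a bijection from $\mathcal O$ to the set of algebra maps $\bigoplus_wK_0B\Sigma_w\to\mathbb F_p$.

**Step 1: $DH(-)$ is a homology theory.** The functor $\mathbb P$ preserves cofibre sequences, and $\mathbb PX=B^2\mathbb P\Sigma^{-2}X$. Perfect $E$-modules are finite cell complexes because $\mathcal O$ is regular local. So they give algebras of finite type.

By Lemma 2.1, $DH(-)$ is exact on cofibre sequences of perfect modules. It commutes with filtered colimits, so it is a homology theory on all $E$-modules.

By (I), its components of weight not a power of $p$ vanish on $E$ and $\Sigma E$. They therefore vanish identically, and $H(X)$ is typical. By Lemma 2.1(2), the odd primitives also have $p$-power weights.

Write $D_i(X)=D_iH(X)$. Note that $D_i(\Sigma E)=0$.

**Step 2: products.** The norm identifies $\mathbb P_wX$ with $(X^{\otimes w})^{h\Sigma_w}$ in $K(n)$-local modules [HS]. In this description the coproduct of $H(X)$ is restriction and the product is transfer. Homotopy fixed points are lax symmetric monoidal. As in [ST], we obtain associative, commutative, unital pairings
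$$\circ:H(X)_w\otimes H(X')_w\to H(X\otimes X')_w.$$

These commute with restriction, so $(x\circ y)_w=x_w\circ y_w$ defines a pairing of curves
$$D_i(X)\times D_i(X')\to D_i(X\otimes X').$$
It is natural in each variable, hence biadditive. It clearly commutes with $V$. The projection formula gives $x_w^p\circ y_{pw}=(x_w\circ y_w)^p$, that is,
$$Fx\circ y=F(x\circ Vy).\tag{3}$$

**Step 3: the coefficients.** By Step 2, $H(E)=\bigoplus K^0B\Sigma_w$ is also the Hopf algebra dual to $\bigoplus K_0B\Sigma_w$. Its curves are truncated algebra maps out of this polynomial algebra, and every such map extends to an algebra map. By (II), $a\mapsto\sum_{w\le p^i}P_w(a)$ induces a ring isomorphism
$$A_i\cong D_i(E).$$
Also $\bigcap J_i=0$. By Chevalley's lemma, the $J_i$ are cofinal with the powers of $\mathfrak m$.

On these groups $V$ is the projection, so $F$ is multiplication by $p$. The map $F$ is injective because $H(E)$ is reduced, and its cokernel is the space of indecomposables. We recover two facts from [R3]:
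$$\operatorname{ann}_{A_i}(p)=J_{i-1}/J_i,\qquad \tau_i:A_i/p\xrightarrow{\ \cong\ }\mathcal O_i/\mathcal O_i\mathfrak m.\tag{4}$$

**Step 4: the odd primitives.** Let $\iota\in\tilde E^0S^2$ be the periodicity class, and write $P_w(\iota)=c_w\iota$. The double suspension
$$\sigma^2:H(X)_w\to H(\Sigma^2X)_w\cong H(X)_w$$
is induced by the diagonal $S^2\to(S^2)^{\wedge w}$. It therefore equals $c_w\circ-$. In particular $c_w$ is primitive.

Let $\epsilon_i\in A_i$ be the curve $1+c_{p^i}$. For $x\in D_i(X)$ we have $\epsilon_ix=1+\sigma^2x_{p^i}$. So $\epsilon_iD_i(X)$ is the image of $\sigma^2$ on the even indecomposables of weight $p^i$. By Lemma 2.1(2),
$$\epsilon_iD_i(X)\cong U_iH(\Sigma X).\tag{5}$$

Take $X=E$. The bar spectral sequence of a polynomial algebra collapses, so (5) gives
$$\ell(\epsilon_iA_i)=\ell(A_i/p)=\ell(\operatorname{ann}p).$$
Since $V\epsilon_i=0$, we have $p\epsilon_i=0$. Comparing lengths,
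$$\epsilon_iA_i=\operatorname{ann}(p)=J_{i-1}/J_i,\qquad\operatorname{ann}(\epsilon_i)=pA_i.\tag{6}$$

**Step 5: $A_i$ is a complete intersection.** For $i\ge1$, (6) gives a minimal free resolution
$$\cdots\xrightarrow{\epsilon_i}A_i\xrightarrow{p}A_i\xrightarrow{\epsilon_i}A_i\to A_{i-1}\to0.$$
So $\operatorname{Tor}^{A_i}_b(A_{i-1},\mathbb F_p)=\mathbb F_p$ for all $b\ge0$. The change of rings spectral sequence then gives
$$\dim\operatorname{Tor}_q^{A_i}(\mathbb F_p,\mathbb F_p)\le\sum_{a\le q}\dim\operatorname{Tor}_a^{A_{i-1}}(\mathbb F_p,\mathbb F_p).$$
Since $A_0=\mathbb F_p$, these Betti numbers grow polynomially. By Gulliksen's theorem [Gu], a local ring with this property is a complete intersection. As $\mathcal O$ is regular of dimension $n$, the ideal $J_i$ is generated by a regular sequence $f_1,\dots,f_n$.

**Step 6: representability.** The dual $(E/f_j)^\vee$ is the fibre of $f_j:E\to E$. Since $f_j$ kills $1\in D_i(E)$, exactness gives a lift $y_j\in D_i((E/f_j)^\vee)$ of $1$. The product $y=y_1\circ\dots\circ y_n$ defines a natural transformation
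$$\pi_0(X/J_i)=[(E/J_i)^\vee,X]\to D_i(X),\qquad g\mapsto g_*y.$$
For $X=E$ it is the identity of $A_i$. For $X=\Sigma E$ both sides vanish. Both sides are homology theories, so it is always an isomorphism. With (5), this gives both isomorphisms of the theorem.

**Step 7: $F$ and $V$.** By Yoneda's lemma, $\circ$ makes $E/J_i$ a homotopy commutative $E$-ring, and $V$ is induced by a ring map. For odd $p$, such a ring structure on a regular quotient is unique up to unique isomorphism, and such a ring map is unique [S2, Theorem 2.6]. By (3), $F$ is induced by an $E/J_i$-linear map sending $1$ to $p$.

To see that this map is unique, note that $A_i$ is self-injective. Induction on cells shows that the pairing $D_i(X)\times D_i(X^\vee)\to A_i$ is perfect for every perfect $X$. Any such map $\phi$ satisfies $\langle\phi x,y\rangle=p\langle x,Vy\rangle$, and this determines $\phi$.

**Step 8: the Poincaré series.** Let $X$ be perfect. The series $\chi_{H(X)}$ is multiplicative in cofibre sequences, so $\chi_{H(X)}=\chi_{H(E)}^{\chi(X)}$. Comparing exponents in (1) gives
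$$(a_i-a_{i-1})-\dim U_i=\chi(X)(\ell A_i-\ell A_{i-1}).$$
We also have $a_i-b_i=\chi(X)\,\ell A_i$. Hence $\dim U_i=b_i-b_{i-1}$, and (1) gives the stated formula. ∎

## 4. The complexes $C(r,i)$

We use the following facts from [S1, R1, R2]. Write $\tau=\tau_1$.

**(III)** The ring $\mathcal O_j$ is complete local, and finite free as a right module, with dual $\Gamma[j]$. It classifies deformations of the $j$-fold Frobenius isogeny. The product of $\Gamma$ is dual to composition of isogenies. The $\Gamma$-module $\omega=\tilde E^0S^2$ is the module of invariant differentials, and $\tau(\iota)=e\otimes\iota$. The element $e$ divides $p$, and $\tau(a)\equiv a^p \pmod e$ holds universally.

**(IV)** The ring $\Gamma$ is Koszul and generated by $\Gamma[1]$. The right module $C^s$ is finite free and vanishes for $s>n$. Let $\mathrm{nul}$ be the module $\mathcal O$ on which $\Gamma[j]$ acts as zero for $j>0$. It has a free resolution with terms $\Gamma\otimes(C^s)^\vee$.

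Thus $\operatorname{Ext}_\Gamma(\mathrm{nul},\omega^r)$ is computed by the complex $C(r)=(C^*,\,\cdot\,e^r)$, of which $C(r,i)$ is a quotient. Each $C^s$ is an $\mathcal O_s$-module. The differentials are linear for the *left* action of $\mathcal O$.

### 4.1 Operations on the ideals $J_i$

An operation of weight $w$ is an element of $\pi_0\mathbb P_wE$. Two elements of $\mathcal O$ agree modulo $J_i$ exactly when all operations of weight at most $p^i$ agree on them modulo $\mathfrak m$. Weights multiply under composition. So an operation of weight $p^j$ sends $J_i$ into $J_{i-j}$, and $C(r,i)$ is well defined.

By (III), we may write $\tau(a)=a^p+e\,\delta(a)$. The coordinates of $\delta$ in a basis of $\mathcal O_1$ are operations of weight $p$, and $\delta(\iota)=1\otimes\iota$.

Choose lifts $\epsilon_i\in J_{i-1}$, and a column $f^{(i)}$ of $n$ generators of each $J_i$.

**Lemma 4.1.** *Let $i\ge1$.*

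1. *$\delta(\epsilon_i)\equiv\epsilon_{i-1}$ and $\tau(\epsilon_i)\equiv e\,\epsilon_{i-1}$ modulo $\mathcal O_1J_{i-1}$.*
2. *$\tau f^{(i)}=M_if^{(i-1)}$, where $M_i\equiv e\,\Theta_i$ modulo $\mathcal O_1J_{i-1}$ for some $\Theta_i\in GL_n(\mathcal O_1)$.*

*Proof.* Let $b\in\mathcal O$ and let $x$ be an operation of positive weight. By the definition of $\epsilon_i$, the following hold modulo $\mathfrak m$:

- $x(b\epsilon_i)\equiv0$ if $x$ has weight less than $p^i$;
- $x(b\epsilon_i)\equiv x(b\iota)/\iota$ if $x$ has weight $p^i$.

Let $y$ have weight $p$, and write $y(\iota)=b\iota$. Applying these rules to the composite $xy$ gives $x(y(\epsilon_i))\equiv x(b\epsilon_{i-1})$ for all $x$ of weight at most $p^{i-1}$. So $y(\epsilon_i)\equiv b\epsilon_{i-1}$ modulo $J_{i-1}$. Taking for $y$ the coordinates of $\delta$ and $\tau$ proves part 1.

For part 2, write $\delta f^{(i)}=\Theta_if^{(i-1)}$. We have
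$$\delta(ba)=\tau(b)\delta(a)+a^p\delta(b),\qquad\delta(a+a')-\delta(a)-\delta(a')\in\mathcal O_1(a,a')^p.$$
Reducing coefficients along $\mathcal O_1\to\mathbb F_p$, we see that $\delta$ induces a linear map
$$J_i/\mathfrak mJ_i\to J_{i-1}/\mathfrak mJ_{i-1},$$
whose matrix is the reduction of $\Theta_i$.

For $j\ge i$ this map sends $\epsilon_{j+1}$ to $\epsilon_j$ modulo the image of $J_j$. Now $J_{j-1}=(\epsilon_j)+J_j$, and $J_j\subset\mathfrak mJ_{i-1}$ for large $j$. So the map is onto, and $\Theta_i$ is invertible. Finally, the $p$-th powers of the entries of $f^{(i)}$ lie in $J_{i-1}^2$, which gives the congruence for $M_i$. ∎

**Lemma 4.2.** *For $i\ge0$, the cohomology of $C(0,i)$ is $\mathbb F_p$ in degree $0$. In general $H^sC(r,i)=0$ for $s>r$.*

*Proof.* Regard $A_\bullet$ as a graded $\Gamma$-module, with $\Gamma[j]$ lowering the index by $j$. By (6) and Lemma 4.1(1), there are exact sequences of $\Gamma$-modules
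$$0\to A_{\bullet-1}\xrightarrow{p}A_\bullet\to A_\bullet/p\to0,\qquad 0\to\omega\otimes A_\bullet/p\xrightarrow{\epsilon}A_\bullet\to A_{\bullet-1}\to0.$$

By (4), $A_\bullet/p$ is the coinduced module $\operatorname{Hom}_{\mathcal O}(\Gamma[\bullet],\mathbb F_p)$. Its Koszul complex is therefore acyclic in each index $i>0$. By the first sequence, $F:C(0,i-1)\to C(0,i)$ is a quasi-isomorphism for $i>0$. Since $C(0,0)=\mathbb F_p$, the first claim follows.

For $r\ge1$, the two sequences identify the cokernel of $F:C(r,i-1)\to C(r,i)$ with the kernel of $V:C(r-1,i)\to C(r-1,i-1)$. By induction on $r$, this complex has no cohomology above degree $r$. Induction on $i$ finishes the proof. ∎

### 4.2 Finiteness

**Lemma 4.3.** *Each $C^s$ is finite free as a left module. For $q\ge0$, the cohomology of $C(q)$ has finite length and is concentrated in degree $n$.*

*Proof.* Let $G$ be the universal $p$-divisible group over $\mathcal O$. A finite locally free subgroup $Z$ of the Cartier dual $G^\vee$ is the same thing as an isogeny $G_Z=(G^\vee/Z)^\vee\to G$.

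The scheme of such subgroups of order $p^j$ is closed in a Grassmannian. Its closed fibre has one geometric point, the Frobenius isogeny. So it is finite over $\mathcal O$ and local. By (III) it is $\operatorname{Spec}\mathcal O_j$, with structure map $\tau_j$.

Hence $C^s$ and all products $\mathcal O_{j_1}\otimes\dots\otimes\mathcal O_{j_s}$ are finite left modules. They have depth $n$ because they are free right modules. By the Auslander–Buchsbaum formula they are free left modules.

Let $\mathcal P_w$ be the finite $\mathcal O$-scheme of nonzero subgroups $Z\subset G^\vee$ of order at most $p^w$, ordered by inclusion. Pullback of differentials makes $\mathcal L(Z)=\omega_{G_Z}^q$ a covariant coefficient system on it. Let $\mathcal N_w$ be the normalized cochain complex of its nerve with these coefficients. It has a coaugmentation $\eta_w:\mathcal L(0)\to\mathcal N_w$.

The fibre of $\eta_w$ has terms
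$$\bigoplus_{j_a\ge1,\ \sum j_a\le w}\mathcal O_{j_1}\otimes\dots\otimes\mathcal O_{j_s}\otimes\omega^q.$$
This is the cobar complex for $\operatorname{Ext}_\Gamma(\mathrm{nul},\omega^q)$, truncated at degree $w$ in $\Gamma$. By (IV), it projects quasi-isomorphically onto $C(q)$ when $w\ge n$. In particular the restriction $\mathcal N_{n+1}\to\mathcal N_n$ is a quasi-isomorphism. All these complexes are bounded and left free, so these statements survive base change.

Base change to a geometric point of $\operatorname{Spec}\mathcal O\setminus\{\mathfrak m\}$. There $G$ has a nonzero étale quotient, so we can fix a subgroup $\mu_p\subset G^\vee$. By rigidity of groups of multiplicative type, over an Artin local base the map $\mu_p\to G^\vee/Z$ is either zero or a closed immersion. Hence
$$\rho(Z)=Z+\mu_p$$
defines an order-preserving morphism $\mathcal P_n\to\mathcal P_{n+1}$.

The isogeny $G_{\rho Z}\to G_Z$ is étale, so $\mathcal L(Z)\to\mathcal L(\rho Z)$ is an isomorphism. Likewise $\mathcal L(0)\cong\mathcal L(\mu_p)$.

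The inclusions $Z\subset\rho Z\supset\mu_p$ give the usual prism homotopies. They show that restriction is homotopic to the composite
$$\mathcal N_{n+1}\xrightarrow{\text{evaluate at }\mu_p}\mathcal L(\mu_p)\cong\mathcal L(0)\xrightarrow{\eta_n}\mathcal N_n.$$
So $\eta_n$ is surjective on cohomology. It is also injective, because evaluation at $\mu_p$ is a retraction.

Thus $C(q)$ is acyclic away from the closed point, and its cohomology has finite length. It is a complex of free modules of length $n=\dim\mathcal O$. By the Peskine–Szpiro acyclicity lemma, it has cohomology only in degree $n$. ∎

### 4.3 Large weights

**Proposition 4.4.** *Fix $r\ge0$. For all sufficiently large $i$ and $0\le s\le n$,*
$$\ell\,H^sC(r,i)=\binom ns\binom{n+r-s}{n}.$$

*Proof.* Put $h_q=\ell\,H^nC(q)$. We first prove that for large $i$,
$$\ell\,H^sC(r,i)=\binom ns h_{n+r-s}.\tag{7}$$
It suffices to show that every infinite set of indices $i$ has an infinite subset on which (7) holds.

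*A free model.* Resolve $C^s\otimes A_{i-s}$ by the Koszul complex $C^s\otimes\Lambda^*(\mathcal O^n)$ on the sequence $f^{(i-s)}$. Call its differential $d_0$. Its terms are finite free left modules.

By Lemma 4.1(2), the differential of $C(r,i)$ lifts to the map $d_1$ given by right multiplication by $\pm e^r\Lambda^a(M_{i-s})$ on $C^s\otimes\Lambda^a$. By Wall's construction [Wa], there are left linear maps
$$d_k:C^s\otimes\Lambda^a\to C^{s+k}\otimes\Lambda^{a+k-1}\qquad(k\ge2)$$
such that $\sum_{k\ge0}d_k$ is a differential and the resulting complex $\Pi_i$ is quasi-isomorphic to $C(r,i)$. Here $C^s\otimes\Lambda^a$ has degree $s-a$.

*The limit.* The underlying finite free module of $\Pi_i$ does not depend on $i$, and $\mathcal O$ is compact. Pass to a subsequence along which all $d_k$ converge, and along which each $\Theta_{i-s}$ converges to some $\Theta^{[s]}\in GL_n(\mathcal O_1)$. Let $\Pi_\infty$ be the limit complex.

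In $\Pi_\infty$ we have $d_0=0$, because $J_i\to0$. So $\Pi_\infty$ is filtered by the subcomplexes $a\ge a_0$. The $a$-th graded piece is $C^*\otimes\Lambda^a$, with differential $\pm e^{r+a}\Lambda^a(\Theta^{[s]})$ in position $s$.

*The graded pieces.* Form the matrix product
$$\Psi_s=\Theta^{[0]}\cdots\Theta^{[s-1]}\in GL_n(\mathcal O_1^{\otimes s}),$$
with the factors placed in successive tensor factors. We claim that $\Psi_s$ has entries in the subring $\mathcal O_s$.

The column $\tau_sf^{(i)}$ equals $M'f^{(i-s)}$ for some matrix $M'$ over $\mathcal O_s$. It also equals $M_i\cdots M_{i-s+1}f^{(i-s)}$. Since $f^{(i-s)}$ is a regular sequence on $\mathcal O_1^{\otimes s}$, the two matrices agree modulo $J_{i-s}$. In the limit, $e^{\otimes s}\Psi_s$ has entries in $\mathcal O_s$.

The element $e^{\otimes s}$ is the derivative of the universal isogeny of degree $p^s$, so it lies in $\mathcal O_s$ and divides $p^s$ there. By (IV), $\mathcal O_1^{\otimes s}/\mathcal O_s$ is a free right module, so it has no $p$-torsion. The claim follows.

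Since $C^s$ is an $\mathcal O_s$-module, multiplication by $\Lambda^a(\Psi_s)$ now identifies the $a$-th graded piece with $\binom na$ copies of $C(r+a)$. By Lemma 4.3, its cohomology lies in total degree $n-a$. The remaining differentials of the filtration raise both $a$ and the total degree, so they vanish. Hence
$$\ell\,H^s\Pi_\infty=\binom ns h_{n+r-s}.$$

*Return to finite $i$.* Consider the spectral sequences of the $\mathfrak m$-adic filtrations. By Artin–Rees they converge, and that of $\Pi_\infty$ degenerates at a finite page. This page has finite length, so it is concentrated in filtrations at most some $c$.

If the differentials of $\Pi_i$ and $\Pi_\infty$ agree modulo $\mathfrak m^N$, their $N$-th pages agree. For large $N>c$ neither spectral sequence has further differentials. So $\Pi_i$ and $\Pi_\infty$ have cohomology of the same lengths. This proves (7).

*The numbers $h_q$.* Lemma 4.2 and (7) for $r=0$ give $h_0=\dots=h_{n-1}=0$. The terms of $C(r,i)$ do not depend on $r$, so its Euler characteristic equals that of $C(0,i)$, which is $1$. Thus
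$$\sum_{s=0}^n(-1)^s\binom ns h_{n+r-s}=1\qquad(r\ge0).$$
The unique solution with these initial values is $h_q=\binom qn$. ∎

**Corollary 4.5.** *The group $\operatorname{colim}_FH^sC(r,i)$ vanishes for $s>0$. For $s=0$ it has length $\binom{n+r}n$.*

*Proof.* The case $s=0$ follows from Proposition 4.4, because $F$ is injective on $H^0$.

The rings $A_i$ are Gorenstein, the maps $p:A_{i-1}\to A_i$ are injective, and the $J_i$ are cofinal with the powers of $\mathfrak m$. So $\operatorname{colim}A_i$ is the injective hull $\mathcal I=H^n_{\mathfrak m}(\mathcal O)$ of $\mathbb F_p$.

The term $C^s\otimes\mathcal I$ of $\operatorname{colim}_F C(r,i)$ is then the top local cohomology of the $\mathcal O_s$-module $C^s$. This can equally be computed with the left action. So, as a left module, it is a finite sum of copies of $\mathcal I$.

The Matlis dual of $\operatorname{colim}_F C(r,i)$ is therefore a complex of finite free modules in homological degrees $0,\dots,n$. Its homology has finite length by Proposition 4.4. By the acyclicity lemma, the homology is concentrated in degree $0$. ∎

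## 5. Proofs of Theorems B and C

### The model

Since $S^{d-m}$ is a suspension, the multiplicative Snaith splitting grades the Hopf algebra $K_*\Omega^mS^d$ by weight. It also splits the Goodwillie tower of $\Sigma^\infty_+\Omega^m$ at $S^d$, as in [K1].

By [Ar, AK, K3], the dual of this tower is a filtration of the $m$-fold bar construction on the Spanier–Whitehead dual of $S^d_+$. This identification respects products and coproducts. The associated graded is the $m$-fold bar construction on the square-zero algebra $S\oplus S^{-d}$.

Let $T=E\oplus\Sigma^{-1}E\in\mathcal A$ be the square-zero algebra with $\Sigma^{-1}E$ in weight $1$. Since $d$ is odd, we obtain an isomorphism of weight-graded Hopf algebras
$$K_*\Omega^mS^d\cong(\mathsf KB^mT)^\vee.$$

For $R\in\mathcal A$ of finite type and $t\ge2$, put
$$h^t(R)=D\big((\mathsf KB^tR)^\vee\big).$$
Duality is exact on Hopf algebras of finite type. So by Lemma 2.1, a cofibre sequence gives a long exact sequence of the groups $h^t$ for $t\ge2$. We must compute $h^m(T)$.

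### The spectral sequence

Let $R_\bullet\to T$ be the monadic bar resolution by free algebras. By (I), each $R_s$ is free on a module that is finite free in each weight. The degeneracies are induced by inclusions of summands of these modules.

So the skeleta of $|R_\bullet|\simeq T$, formed in $\mathcal A$, have cofibres $B^s\mathbb PN_s$, where $N_s$ is the nondegenerate summand. This summand lies in weights greater than $s$, so the filtration is finite in each weight.

Applying $h^*$ gives a spectral sequence
$$\mathcal E_1^{s,t}=h^t(\mathbb PN_s),\qquad\mathcal E_2^{s,t}=\pi^sh^t(R_\bullet)\ \Longrightarrow\ h^{t-s}(T)\qquad(t-s\ge3).$$
Its differentials are $d_k:\mathcal E_k^{s,t}\to\mathcal E_k^{s+k,t+k-1}$. The identification of $d_1$ with the alternating sum of faces is the usual Bousfield–Kan one; by Yoneda's lemma it holds already in the homotopy category of $\mathcal A$.

Differentials into the fringe $t-s=2$ land in cosimplicial cocycles, since consecutive maps in a Puppe sequence compose to zero. So $\mathcal E_2$ controls their targets too.

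### The second page

Let $\mathcal F$ be the homotopy category of algebras $\mathbb PM$, with $M$ finite free in each positive weight. A map out of $\mathbb PM$ is determined by the images of a basis of $M$. So $\pi_*$ identifies $\mathcal F$ with the category of free weight-graded algebras of finite type over the theory of $E$-power operations [R1].

The simplicial object $\pi_*R_\bullet$ is a free resolution of $\pi_*T$. Any two free resolutions are simplicially homotopy equivalent, by an equivalence unique up to homotopy. Since $h^t$ is a functor on $\mathcal F$, we may compute $\mathcal E_2$ from any free resolution of finite type.

Let $L_\bullet$ be the simplicial $\Gamma$-module associated by Dold–Kan to the Koszul resolution of $\mathrm{nul}$, with $(C^s)^\vee$ in weight $p^s$. By (I), the exterior algebra $\Lambda(L_\bullet)$, with generators in degree $-1$, is a simplicial object of $\mathcal F$. The augmentation $L_\bullet\to\mathrm{nul}$ is an $\mathcal O$-linear homotopy equivalence. So $\Lambda(L_\bullet)$ is a free resolution of $\Lambda(\mathrm{nul})=\pi_*T$.

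The functor $L\mapsto h^t(\Lambda L)$ on free $\Gamma$-modules is additive. Therefore
$$\mathcal E_2^{s,t}=\operatorname{Ext}^s_\Gamma\big(\mathrm{nul},\,h^t(\mathbb P\Sigma^{-1}E)\big).$$

If $t$ is even, $H(\Sigma^{t-1}E)$ is exterior and this group vanishes.

Let $t=2r+1$. A class in $\pi_{2r}E=\omega^r$ defines an algebra map $\mathbb P\Sigma^{2r}E\to E$, and hence a curve in $H(\Sigma^{2r}E)^\vee$. By Step 3 of §3, this identifies $h^t(\mathbb P\Sigma^{-1}E)$ with $\omega^r\otimes A_\bullet$.

An element of $\Gamma$ acts here through its $2r$-fold suspension. This is its usual action on $\tilde E^0S^{2r}=\omega^r$. A generator of weight $p^s$ contributes $\omega^r\otimes A_{i-s}$ in weight $p^i$.

So $\mathcal E_2^{s,2r+1}$ is $H^sC(r,i)$ in weight $p^i$, with the stated $F$ and $V$. It vanishes in all other weights. In particular $K_*\Omega^mS^d$ is typical.

### Differentials

The central subgroup $\mathbb F_p^\times$ of the Morava stabilizer group acts on $E$. Since $T$ and $R_\bullet$ are base changes from the sphere spectrum, it acts on the spectral sequence.

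It acts trivially on each $\mathcal O_j$, because scalars preserve subgroups. So it acts trivially on $\Gamma$, and it acts on $\Lambda(L_\bullet)$ fixing the generators. The comparison of resolutions is equivariant up to homotopy, by its uniqueness. Hence $\zeta\in\mathbb F_p^\times$ acts on $\mathcal E_2^{s,2r+1}$ as it does on $\pi_{2r}E$, by the Teichmüller scalar $\zeta^r$.

Only odd differentials can occur, and
$$d_{2q+1}:\mathcal E^{s,2r+1}\to\mathcal E^{s+2q+1,\,2(r+q)+1}\qquad(q\ge1)$$
vanishes unless $p-1$ divides $q$. A nonzero differential therefore has $q\ge p-1$. Its target imposes two conditions.

- We need $s+2q+1\le n$, so $n\ge2p-1$.
- By Lemma 4.2 we need $s+2q+1\le r+q$. The total degree of the target is then $2r-s\ge s+2q+2\ge2p$.

So if $n\le2p-2$ or $m<2p$, no differential enters or leaves total degree $m$. This proves Theorem B. ∎

### Proof of Theorem C

By Proposition 4.4, for large $i$ the second page has the following length in total degree $m$:
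$$\sum_{s+2j=m-1}\binom ns\binom{n+j}n=[z^{m-1}]\,\frac{(1+z)^n}{(1-z^2)^{n+1}}=[z^{m-1}]\,\frac1{(1-z)^n(1-z^2)}.$$
Here $j=r-s\ge0$. This number bounds $\lambda_i$ for large $i$, and equals it when the spectral sequence collapses.

Each Snaith summand is a finite complex, so its Euler characteristic in K-homology equals its rational Euler characteristic. Rationally, $H_*\Omega^mS^d$ is free graded-commutative on one class of weight $1$. This class is even exactly when $m$ is odd. Hence
$$\chi_{K_*\Omega^mS^d}(z)=(1-z)^{(-1)^m}.$$

Compare this with (1). Above weight $1$, there are exactly $\lambda_i-\lambda_{i-1}$ exterior generators in weight $p^i$, and none in other weights. So $\lambda_i$ is nondecreasing. It is bounded, hence eventually constant.

In weight $1$ there is a single class. For $m$ odd it is even, and $\lambda_0=1$. For $m$ even it is an exterior generator, and $\lambda_0=0$. Parts 1 and 3 follow.

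The quotient of $K_*\Omega^mS^d$ by its nilradical is a reduced even Hopf algebra. It is polynomial by Borel's theorem. Its Dieudonné module is $D$ modulo $F$-power torsion. So its number of generators is the length of $\operatorname{colim}_FD_i$.

Apply the exact functor $\operatorname{colim}_F$ to the spectral sequence. By Corollary 4.5 only the line $s=0$ remains, so the resulting spectral sequence collapses for every $n$. The length is therefore $\binom{n+r}n$ for $m=2r+1$, and zero for $m$ even. This proves part 2. ∎

### Two examples

*Height one.* For $i\ge1$, the complex $C(r,i)$ is $\mathbb Z/p^{i+1}\xrightarrow{p^r}\mathbb Z/p^i$. So $\lambda_i-\lambda_{i-1}$ equals $1$ for $1\le i\le\lfloor m/2\rfloor$, and $0$ for larger $i$.

*Weight $p$.* Put $\nu=(p^n-1)/(p-1)$. The complex $C(r,1)$ is $A_1\to\mathbb F_p[e]/e^\nu$, with image $(e^r)$. So $\lambda_1-\lambda_0=\min(\lfloor m/2\rfloor,\nu)$. This agrees with the weight $p$ calculation in [BHK].
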